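# A limit law for the thickest point of the Cauchy process and of planar Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Daviaud found the first-order asymptotics of the largest time that the Cauchy process spends in an interval of radius $\varepsilon$. We find the second-order term and prove that the remaining fluctuation converges to a randomly shifted Gumbel law. The shift is given by the total mass of a critical multiplicative chaos built from the path. The same proof gives the limit law for planar Brownian motion, for which tightness was known.

## 1. Results

Let $d\in\{1,2\}$. For $d=1$ consider the standard Cauchy process, and for $d=2$ standard planar Brownian motion, both started at $0$. Let $\mu$ be the occupation measure up to the exit time from the unit ball of $\mathbb R^d$. Put
$$\mu^*(\varepsilon)=\sup_x\mu(\{y:|y-x|<\varepsilon\}),\qquad t=\log(1/\varepsilon).$$

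**Previous results.** For the Cauchy process, Daviaud [D] proved that $\mu^*(\varepsilon)/(\varepsilon t^2)\to2/\pi$ almost surely. I know of no sharper result for this process.

For $d=2$, the first order is due to Dembo, Peres, Rosen and Zeitouni [DPRZ]. Rosen [R] found the second order and proved tightness. Jego [J] constructed critical Brownian multiplicative chaos and conjectured, in the random walk setting, that it governs the limit law of the maximum.

Limit laws are known for related quantities, such as the most visited leaf of a regular tree [BL] and two-dimensional cover times [DeRZ, LS].

**Theorem 1.** *For the Cauchy process there are a constant $\kappa\in(0,\infty)$ and a random variable $Z$, with $0<Z<\infty$ a.s., such that for every $y\in\mathbb R$*
$$\lim_{\varepsilon\to0}P\Big(\mu^*(\varepsilon)\le\frac{2\varepsilon}{\pi}\,\big(t^2-2t\log t+yt\big)\Big)=E\exp(-\kappa Ze^{-y}).$$

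We prove a stronger statement, which covers both dimensions and identifies $Z$ and $\kappa$.

View $\mathbb R^d$ as a subset of $\mathbb C$. Let $U=\mathbb C\setminus\{x\in\mathbb R:|x|\ge1\}$ if $d=1$, and let $U$ be the unit disc if $d=2$. Let $B$ be planar Brownian motion from $0$, stopped at its exit time $\tau$ from $U$. As in [D], we realize the Cauchy process as $B$ observed at the inverse local time of the real axis.

For a measure $\nu$, let $A(\nu)$ be the terminal value of the associated continuous additive functional, normalized by $A(f\,dz)=2\pi\int_0^\tau f(B_s)\,ds$. For $x\in\mathbb R^d$ we use the following notation:

- $D_{x,s}$ is the closed planar disc with centre $x$ and radius $e^{-s}$, and $C_{x,s}$ is its boundary;
- $\sigma_{x,s}$ and $\nu_{x,s}$ are the uniform probability measures on $C_{x,s}$ and on $D_{x,s}\cap\mathbb R^d$.

Set
$$\gamma=\sqrt{2d},\qquad R_x(s)=\sqrt{A(\sigma_{x,s})},\qquad S_x(s)=\gamma s-R_x(s),\qquad V_t(x)=\sqrt{A(\nu_{x,t})}.$$
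Then $V_t^*=\sup_xV_t(x)$ equals $\sqrt{\pi\mu^*(\varepsilon)/\varepsilon}$ for $d=1$, and $\sqrt{2\mu^*(\varepsilon)/\varepsilon^2}$ for $d=2$. Finally let $K_\delta=\{x\in\mathbb R^d:\delta\le|x|\le1-\delta\}$ and
$$m_t=\gamma t-\frac2\gamma\log t,\qquad Z_s(K_\delta)=\sqrt s\int_{K_\delta}S_x(s)\,e^{\gamma R_x(s)-ds}\,dx.$$

**Theorem 2.** *Let $d\in\{1,2\}$. For $0<\delta\le1/4$, $Z_s(K_\delta)$ converges in probability as $s\to\infty$. As $\delta\downarrow0$ the limits increase to a random variable $Z$ with $0<Z<\infty$ a.s. For every event $\mathcal A$ and every $u\in\mathbb R$,*
$$\lim_{t\to\infty}P\big(\mathcal A\cap\{V_t^*\le m_t+u\}\big)=E\big[1_{\mathcal A}\exp(-\kappa Ze^{-\gamma u})\big].$$
*Here $\kappa=4^d\alpha/\sqrt{\pi d}$, and $\alpha\in(0,\infty)$ is the Gaussian constant of Proposition 6.*

Theorem 1 follows by squaring. For $d=2$, $Z$ is the total mass of Jego's measure, so Theorem 2 gives the Brownian version of his conjectured law for the maximum. We make no claim about lattice walks.

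**Method.** We use the barrier and second moment scheme of Bramson, Ding and Zeitouni [BDZ], the Bessel description of circle local times used in [J], and decoupling across annuli as in [DPRZ]. A decomposition into boxes and corridors like ours is used in [DeRZ]. Two devices keep the proof short. First, an isomorphism theorem replaces the last $t^{1/4}$ scales by a Gaussian field, which lets most estimates lose polynomial factors. Second, the resulting constant converges by subadditivity.

## 2. Preliminaries

Until Section 6, fix $\delta$ and $u$, and write $K=K_\delta$ and $\lambda=\kappa e^{-\gamma u}$. Constants $c,C$ may depend on $\delta$ and $u$. The scales $h,k,s$ are real numbers larger than a constant depending on $\delta$. The symbol $\eta_k$ denotes deterministic quantities tending to $0$ as $k\to\infty$. Put
$$\beta(s)=\log^2s,\qquad s^+=s+10\log s.$$
By lower semicontinuity, the supremum defining $\mu^*$ may be taken over rational points. We may therefore use continuous versions of our fields. Standard facts on Bessel processes, excursions and the Ray–Knight theorem are in [RY].

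### 2.1 Tails and continuity

**Lemma 3.**

(a) *For $x\in K$, both $Ee^{\gamma R_x(s)}$ and $Ee^{\gamma V_s(x)}$ are at most $Cse^{ds}$.*

(b) *With probability at least $1-Ce^{-cs^2}$,*
$$|V_s(x)^2-V_s(x')^2|\le1,\qquad |R_x(s')^2-R_{x'}(s'')^2|\le1$$
*whenever $x,x'\in K$, $s',s''\in[s,s+1]$ and $e^s|x-x'|+|s'-s''|\le4s^{-10}$.*

(c) *The event $\Omega_h=\{S_x(s)\ge-\beta(s)\text{ for all }x\in K,\ s\ge h\}$ has probability tending to $1$ as $h\to\infty$.*

*Proof.* (a) Let $A$ be $A(\sigma_{x,s})$ or $A(\nu_{x,s})$. The logarithmic bound on the Green function of $U$ gives $\sup_zE_zA\le2(s+C_0)$. By Kac's moment formula, $Ee^{\theta A}\le s+C_0+1$ for $\theta=1/(2(s+C_0+1))$. Now use $\gamma\sqrt A\le\theta A+\gamma^2/(4\theta)$.

(b) The argument is in the style of [BK]. Let $\nu,\nu'$ be two measures of the same type, at parameter distance $\varrho=e^s|x-x'|+|s'-s''|\le1$. The logarithmic potential $p$ of $\nu-\nu'$ satisfies $\|p\|_\infty\le C\varrho^{1/2}$. Let $Y$ be the difference of the two additive functionals. Then
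$$e(z):=E_zY_\tau=2\big(p(z)-E_zp(B_\tau)\big)=O(\varrho^{1/2}),$$
$$E_zY_\tau^2=2E_z\int_0^\tau e(B)\,dY\le Cs\varrho^{1/2}.$$
The process $Y+e(B)$ is a martingale. Doob's inequality gives $P_z(\sup|Y|>C\sqrt s\varrho^{1/4})\le1/2$ for all $z$. By the strong Markov property, $P(\sup|Y|>jC\sqrt s\varrho^{1/4})\le2^{-j}$.

Dyadic chaining gives continuous versions. It also gives an exponential tail, at scale $\sqrt s\,(s^{-10})^{1/4}=s^{-2}$, for the oscillation on a parameter box of diameter $O(s^{-10})$. Take a union bound over $s^Ce^{ds}$ boxes.

(c) By (a), $P(S_x(s)<1-\beta(s))\le Cse^{-ds-\gamma\beta(s)}$. Sum this over the net of (b), and then over integer scales. ∎

### 2.2 The Bessel process

Under $\mathbf P_{k,r}$, let $R$ be a zero-dimensional Bessel process with $R(k)=r$. Always write $S(s)=\gamma s-R(s)$ and $a=\gamma k-r$. Under $\mathbf W_{k,a}$, let $S$ instead be a standard Brownian motion with $S(k)=a$. Define
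$$w_s(r)=\sqrt{r/\gamma}\;e^{\gamma r-ds},\qquad \Pi=1\{R>0\text{ on }[k,s]\}\exp\Big(-\frac38\int_k^sR^{-2}\Big).$$
Before absorption at $0$, the density of the Bessel law with respect to Wiener measure is $(r/R(s))^{1/2}\Pi$. Cameron–Martin then gives, for functionals $F\ge0$ of the path on $[k,s]$,
$$\mathbf E_{k,r}[F\,w_s(R(s))]=w_k(r)\,\mathbf W_{k,a}[F\,\Pi].\tag{1}$$
Since $R$ has negative drift, $e^{\gamma R(s)-ds}$ is a supermartingale. Hence
$$\mathbf E_{k,r}\,e^{-\gamma S(s)}\le e^{-ds}e^{\gamma r-dk}.\tag{2}$$

### 2.3 The Poisson model

Let $g(z,w)=\log(|1-z\bar w|/|z-w|)$, and let $\Phi$ be the Gaussian field on the unit disc with covariance $g$.

Take a Poisson number, with mean $r^2/(2\Delta)$, of independent Brownian motions. Start them uniformly on $C_{0,\Delta}$ and stop them on the unit circle. For $\nu$ supported in $D_{0,\Delta}$, let $\mathcal L_r(\nu)$ be the sum of their functionals $A(\nu)$. We only use linear combinations of measures $\nu_{z,s}$. By translation and scaling, this defines the *Poisson model of height $r$* in any disc.

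**Lemma 4.**

(a) *If $\nu$ is a probability measure with $\sup_z\int g(z,w)\nu(dw)\le\bar g$, then for $m,\theta\ge0$*
$$P(\mathcal L_r(\nu)>m^2)\le\exp\big(-\theta(m-r)+\theta^2\bar g/2\big).$$

(b) *Let $W(\nu)$ be the Wick square of $\Phi$ integrated against $\nu$. Take $\Phi$ independent of $\mathcal L_r$. Jointly for finitely many probability measures $\nu$,*
$$\mathcal L_r(\nu)+W(\nu)\ \overset{\rm law}=\ r^2+2r\Phi(\nu)+W(\nu).$$

Part (b) is the known continuum form of the generalized second Ray–Knight theorem [EKMRS]; see [ALS]. We include the calculation to fix constants.

*Proof.* We have $\int g(z,w)\sigma_{0,\Delta}(dz)=\Delta$ on $D_{0,\Delta}$. So Kac's formula gives, for small signed $\nu$,
$$\log Ee^{\mathcal L_r(\nu)}=r^2\sum_{j\ge1}2^{j-1}\int g(w_1,w_2)\cdots g(w_{j-1},w_j)\,d\nu^{\otimes j}.\tag{3}$$
In (a), this yields $\log Ee^{b\mathcal L_r(\nu)}\le r^2b/(1-2b\bar g)$ for $0\le 2b\bar g<1$. For $m>r>0$, choose $1-2b\bar g=r/m$. The resulting bound is $\exp(-(m-r)^2/(2\bar g))$, which implies (a). The other cases are trivial.

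For (b), let $T$ be the operator on the Cameron–Martin space of $\Phi$ with $\langle Tf,f\rangle=\int f^2d\nu$. Its squared Hilbert–Schmidt norm is $\iint g^2\,d\nu\,d\nu<\infty$. Let $f=\int g(\cdot,w)\nu(dw)$. Diagonalizing $T$ gives, for small signed $\nu$,
$$Ee^{W(\nu)+2r\Phi(\nu)}=Ee^{W(\nu)}\exp\big(2r^2\langle f,(1-2T)^{-1}f\rangle\big).$$
The last exponent is the sum of the terms $j\ge2$ in (3). So the joint Laplace transforms agree near $0$. ∎

### 2.4 Decoupling

Fix $x\in K$ and $k$. A *crossing* of the annulus between $C_{x,k}$ and $C_{x,k^+}$ is a segment of the path from a last visit to one circle to the next visit to the other. Deleting the crossings leaves $N_{x,k}$ *inner pieces* and $N_{x,k}+1$ *outer pieces*. Shift each piece to start at time $0$.

Let $\mathcal O_{x,k}$ be generated by the outer pieces. They contain the whole path outside $D_{x,k}$, while the inner pieces contain the whole path in $D_{x,k^+}$.

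From $C_{x,k}$, the motion leaves $U$ before hitting $C_{x,k^+}$ with probability at least $c/k$. Hence $P(N_{x,k}>i)\le e^{-ci/k}$. For a large constant $C_1$, put $\Theta_{x,k}=\exp(C_1(N_{x,k}+k^3)k^{-9})$. With $\Xi_{x,k}=\Theta_{x,k}1\{N_{x,k}>k^3\}$, we get
$$1\le\Theta_{x,k}\le1+Ck^{-6}+\Xi_{x,k},\qquad E\,\Xi_{x,k}^2\le Ce^{-ck^2}.\tag{4}$$

**Lemma 5.** *Let $s\ge k^+$. Let $F$ be a functional of $R_x$ on $[k^+,s]$ with $0\le F\le1\{R_x(s)\le3s\}$. Let $H\in[0,1]$ be a function of finitely many $A(\nu)$, with each $\nu$ supported in $D_{x,s^+}$. Let $\bar H(r)$ be its mean in the Poisson model of height $r$ in $D_{x,s}$, and put*
$$\psi(r)=\mathbf E_{k^+,r}[F\,\bar H(R(s))],\qquad \hat\psi=E[\psi(R_x(k^+))\mid\mathcal O_{x,k}].$$
*Then*
$$\Theta_{x,k}^{-1}\hat\psi-e^{-s^3}\le E[FH\mid\mathcal O_{x,k}]\le\Theta_{x,k}\big(\hat\psi+e^{-s^3}\big).$$
*If $H=1$, this holds for all $F\ge0$, without the terms $e^{-s^3}$.*

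*Proof.* Write $N=N_{x,k}$ and $\Delta=10\log k$. By the last-exit decomposition, a crossing is, given the past, a Brownian excursion across the annulus. In logarithmic coordinates it is a three-dimensional Bessel process run from $0$ to $\Delta$, together with an independent Brownian angle. Its angular displacement therefore has density
$$p(\theta)=1+\sum_{j\ne0}\frac{j\Delta}{\sinh j\Delta}e^{ij\theta}=1+O(k^{-9})$$
with respect to the uniform law.

Consider the reference law in which each piece after the first starts at an independent uniform point of its circle. With respect to it, the true law of the pieces has a density which is a product of $2N$ values of $p$. Consequently, given $\mathcal O_{x,k}$, the inner pieces have density $\exp(O(Nk^{-9}))$ with respect to $\mathbb Q_N$. Here $\mathbb Q_N$ is their law for $N$ independent Brownian motions started uniformly on $C_{x,k^+}$ and stopped on $C_{x,k}$.

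Under $\mathbb Q_N$, the process $R_x^2$ is the total local time of the one-dimensional Brownian motions obtained by time-changing $-\log|B-x|$. By Ray–Knight, $R_x$ is a zero-dimensional Bessel process after time $k^+$. By Itô's excursion theory, given $R_x$ on $[k^+,s]$, the number $N_{x,s}$ is Poisson with mean $R_x(s)^2/(2(s^+-s))$. When $R_x(s)\le3s$, it exceeds $s^3$ with conditional probability at most $e^{-s^3}$.

Now apply the density comparison at scale $s$ to these $N$ motions. The functional $F$ depends only on their outer pieces at that scale, and $H$ only on their inner pieces. This gives
$$e^{-Cs^{-6}}\mathbb Q_N[\psi(R_x(k^+))]-e^{-s^3}\le\mathbb Q_N[FH]\le e^{Cs^{-6}}\mathbb Q_N[\psi(R_x(k^+))]+e^{-s^3}.$$
Finally apply the comparison at scale $k$ to $FH$ and to $\psi(R_x(k^+))$. If $H=1$, the comparison at scale $s$ is not needed. ∎

The proof also shows that, given $N_{x,k}=N\ge1$, the law of $R_x(k^+)^2$ is equivalent to a gamma law.

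## 3. The Gaussian constant

Let $\Psi=\Phi+\mathfrak h$, where
$$\mathfrak h(z)=\sum_{j\ge1}j^{-1/2}\big(\xi_j\operatorname{Re}z^j+\xi_j'\operatorname{Im}z^j\big)$$
has independent standard Gaussian coefficients, independent of $\Phi$. The covariance of $\Psi$ on the unit disc is exactly $\log(1/|z-w|)$. For $J\ge2$ put
$$Q_0=[-\tfrac18,\tfrac18]^d,\qquad M_J=\max_{z\in Q_0}\Psi(\nu_{z,J})-\gamma J.$$

Let $Y$ be the maximum of $\Psi(\nu_{z,J+\Delta})-\gamma(J+\Delta)$ over a translate of $e^{-\Delta}Q_0$ contained in $Q_0$. Comparing covariances, $Y$ has the law of $M_J+\sqrt\Delta\,\xi-\gamma\Delta$, with $\xi$ an independent standard Gaussian. Hence, for $\varphi\ge0$,
$$e^{d\Delta}E[e^{\gamma Y}\varphi(Y)]=E\big[e^{\gamma M_J}\varphi(M_J+\sqrt\Delta\,\xi)\big].\tag{5}$$

**Proposition 6.** *The quantity $\alpha_J=E[(M_J)_+e^{\gamma M_J}]$ converges to a limit $\alpha\in(0,\infty)$. Moreover, for $J\ge3$,*
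$$Ee^{\gamma M_J}\le CJ^{-1/4},\qquad P(M_J>y)\le Ce^{-\gamma y-cy^2/J}\quad(y\ge0).\tag{6}$$

*Proof.* **Tails.** Choose $T\in(\log2)\mathbb N$ with $J-T\in[2,3)$. Divide $Q_0$ into $e^{dT}$ dyadic cells. Consider Brownian motion indexed by the dyadic tree, splitting into $2^d$ branches at times $0,\log2,\dots,T-\log2$. On each cell, add to its value at time $T$ an independent rescaled copy of $(\Psi(\nu_{z,J-T}))_{z\in Q_0}$.

Within a cell, this field has the covariance of $\Psi(\nu_{\cdot,J})$. For points in different cells whose smallest common dyadic cube has generation $i$, its covariance is $i\log2$. That of $\Psi(\nu_{\cdot,J})$ is at least $i\log 2$, since the two supports lie in a set of diameter at most $2^{-i}$.

By Slepian's inequality, $M_J$ is stochastically dominated by $\max_v(X_v(T)+\zeta_v)$. Here $v$ runs over cells, and $X_v$ is the Brownian motion along the branch of $v$ with added drift $-\gamma$. The $\zeta_v$ are independent copies of $M_{J-T}$, so they have uniformly Gaussian tails.

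A union bound with exponential moment $\gamma+\theta$ gives $P(M_J>y)\le Ce^{-\gamma y-\theta y+C\theta^2J}$ for $\theta\ge0$. This proves the second bound in (6).

Next let $L=y_++2\log J$. There are at most $2^de^{ds}$ branches at time $s$, and $e^{\gamma X_v(s)+ds}$ is a martingale. So some branch reaches $L$ with probability at most $2^de^{-\gamma L}$. By Cameron–Martin and reflection, the expected number of branches that stay below $L$ and satisfy $X_v(T)+\zeta_v>y$ is at most
$$CT^{-3/2}E\int_{y-\zeta_v}^\infty L(L-z)_+e^{-\gamma z}\,dz\le CT^{-3/2}L(1+L-y)e^{-\gamma y}.$$
Therefore, for all real $y$,
$$P(M_J>y)\le CJ^{-3/2}(\log J)(\log J+|y|)e^{-\gamma y}.\tag{7}$$
Integrate $\gamma e^{\gamma y}P(M_J>y)$, using (7) for $|y|\le J^{3/5}$, the second bound in (6) for larger $y$, and the bound $1$ for smaller $y$. This gives the first bound in (6).

**Convergence.** Cover $Q_0$ by $\lceil e^\Delta\rceil^d$ translates of $e^{-\Delta}Q_0$ lying in $Q_0$. By (5),
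$$\alpha_{J+\Delta}\le(\lceil e^\Delta\rceil e^{-\Delta})^d\,E\big[e^{\gamma M_J}(M_J+\sqrt\Delta\,\xi)_+\big].$$
We have $E(y+\sqrt\Delta\,\xi)_+-y_+\le\sqrt\Delta\,e^{-y^2/(2\Delta)}$. Together with (7), this gives
$$\alpha_{J+\Delta}\le(\lceil e^\Delta\rceil e^{-\Delta})^d\big(\alpha_J+C_\Delta J^{-3/2}\log^2J\big),$$
with $C_\Delta$ locally bounded in $\Delta$.

For $\Delta=\log2$ the prefactor is $1$ and the errors are summable. Fix $b>0$. Every sufficiently large $J'$ is reached from $J$ by steps of size $\log2$, followed by one step of size in $[b,b+1]$. Thus
$$\limsup_{J'\to\infty}\alpha_{J'}\le(1+e^{-b})^d(\alpha_J+CJ^{-1/3})<\infty.$$
Let $b\to\infty$, and then take the lower limit in $J$. This proves convergence.

**Positivity.** We use the following case of a result of Ding, Roy and Zeitouni [DiRZ, Lemma 2.2]. Suppose that a centred Gaussian field on $\{0,\dots,N-1\}^d$ has covariance $\log N-\log_+|v-v'|+O(1)$, uniformly. Then, for $1\le z\le\sqrt{\log N}$, its maximum exceeds $\gamma\log N-\frac3{2\gamma}\log\log N+z$ with probability at least $cze^{-\gamma z}$.

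This applies to $\Psi(\nu_{\cdot,J})$ on a grid of spacing $1/(4N)$, with $N=\lfloor e^J\rfloor$. For large $J$ it gives $P(M_J>y)\ge cyJ^{-3/2}e^{-\gamma y}$ on $1\le y\le\sqrt J/2$. Hence $\alpha_J\ge\gamma\int_0^\infty ye^{\gamma y}P(M_J>y)\,dy\ge c$. ∎

## 4. One block

From now on $t$ is large, and
$$J=t^{1/4},\quad n=t-J,\quad m=m_t+u,\quad b_t=\tfrac14(1+t^{-30})e^{-n^+},\quad v_t=b_t^d.$$
A *block* is a cube $x+e^{-n^+}Q_0\subset K$ with $x\in b_t\mathbb Z^d$. We identify it with its centre $x$. Distinct blocks are at distance at least $t^{-C}e^{-n}$.

The *mesh* of block $x$ is its intersection with $x+t^{-10}e^{-t}\mathbb Z^d$. It has at most $t^Ce^{dJ}$ points. Block $x$ is *successful* if $V_t(z)>m$ for some $z$ in its mesh. Call this event $H_x$.

With probability tending to $1$,
$$\text{every }z\in K\text{ with }V_t(z)^2>m^2+1\text{ lies in a successful block.}\tag{8}$$
Indeed, the part of $K$ outside the blocks is covered by $Ct^{10d-30}e^{dt}$ cubes of side $t^{-10}e^{-t}$. Lemma 3(a) gives $P(V_t(z)>m)\le Ct^3e^{-dt}$ for each $z\in K$. A union bound and Lemma 3(b) prove (8).

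Let $q(y)$ be the probability of $H_x$ in the Poisson model of height $\gamma n-y$ in $D_{x,n}$. It does not depend on $x$. Define
$$f_t(y)=\sqrt{\frac2\pi}\,\frac{n^{-3/2}q(y)}{v_t\,w_n(\gamma n-y)}\,1\{-\beta(n)\le y<\gamma n\}.$$

**Lemma 7.** *As $t\to\infty$,*
$$\int y_+f_t(y)\,dy\to\lambda,\qquad\int f_t(y)\,dy=O(t^{-1/16}),\qquad\int_J^\infty yf_t(y)\,dy\to0.$$

*Proof.* Rescale $D_{x,n}$ to the unit disc. The block becomes $e^{-\Delta}Q_0$ with $\Delta=10\log n$, and the measures become $\nu_{z,J}$. With $r=\gamma n-y$ and $c_t=\frac2\gamma\log t-u$, we have $m-r=\gamma J+y-c_t$.

Apply Lemma 4(a) with $\bar g=J+C$ and $\theta\in\{\gamma,\gamma+1\}$. A union bound over the mesh gives
$$q(y)\le t^Ce^{-\gamma y}\min\{1,e^{J/2-y}\}.\tag{9}$$
So the range $y\ge J$ contributes at most $t^Ce^{-J/2}$ to each of the three integrals. The singularity of $1/w_n$ at $0$ is integrable and causes no difficulty.

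Now let $|y|\le J$, so that $r\asymp t$ and $m-r=O(J)$. Each $W(\nu_{z,J})$ belongs to the second Wiener chaos and has variance $2\iint g^2\,d\nu_{z,J}\,d\nu_{z,J}\le CJ^2$. It therefore has exponential tails at scale $J$. So $|W(\nu_{z,J})|\le t^{3/4}$ on the whole mesh, except with probability $e^{-c\sqrt t}$. Also
$$\frac{m^2-r^2\pm2t^{3/4}}{2r}=m-r+O(t^{-1/4}).$$
By Lemma 4(b), up to an error $e^{-c\sqrt t}$, $q(y)$ lies between the probabilities that the mesh maximum of $\Phi(\nu_{z,J})$ exceeds $m-r\pm Ct^{-1/4}$.

Next replace $\Phi$ by $\Psi$, and the mesh by the whole block. This changes the maximum by at most $2/t$, except with probability $e^{-ct^3}$. Indeed, the coefficients of $\mathfrak h$ on $D_{0,\Delta}$ are of size $n^{-10j}$. Also $\operatorname{Var}(\Psi(\nu_{z,J})-\Psi(\nu_{z',J}))\le C(e^J|z-z'|)^{1/2}$, which is $O(t^{-5})$ on a mesh cell, so Gaussian chaining applies.

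Let $Y=\max_{z\in e^{-\Delta}Q_0}\Psi(\nu_{z,J})-\gamma J$ and $c_t^\pm=c_t\pm Ct^{-1/4}$. We have shown that, uniformly for $-\beta(n)\le y\le J$,
$$P(Y+c_t^->y)-e^{-c\sqrt t}\le q(y)\le P(Y+c_t^+>y)+e^{-c\sqrt t}.$$
In the same range,
$$f_t(y)=(1+o(1))\sqrt{2/\pi}\,4^dt^{-2}e^{d\Delta}e^{\gamma y}q(y).$$
The additive errors are negligible, since $J=o(\sqrt t)$. By (5) and $e^{\gamma c_t}=t^2e^{-\gamma u}$,
$$t^{-2}e^{d\Delta}\int e^{\gamma y}P(Y+c_t^\pm>y)\,dy\le C\,Ee^{\gamma M_{J-\Delta}},$$
$$t^{-2}e^{d\Delta}\int y_+e^{\gamma y}P(Y+c_t^\pm>y)\,dy=\frac{e^{-\gamma u}+o(1)}\gamma\Big(\alpha_{J-\Delta}+O(\log t)\,Ee^{\gamma M_{J-\Delta}}\Big).$$
In these two integrals the range $y>J$ is negligible, by (6) and $Y\le M_J$. Proposition 6 finishes the proof, since $\sqrt{2/\pi}\,4^d\alpha/\gamma=\kappa$. ∎

**Lemma 8.** *Let $s\ge2k$ and $a\ge-\beta(k)$. Under $\mathbf W_{k,a}$, the density of $S(s)$ at $y$, on the event $\{S\ge-\beta\text{ on }[k,s]\}$, is at most*
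$$\sqrt{2/\pi}\,(s-k)^{-3/2}\,\big(a_++\beta(2k)\big)\big((1+\eta_k)y_++C\beta(s)^2\big).$$

*Proof.* Put $L=\beta(2k)$. By reflection, paths staying above $-L$ contribute at most $\sqrt{2/\pi}\,(s-k)^{-3/2}(a+L)(y+L)_+$.

Any other admissible path has its minimum in $(-l-1,-l]$ for some $l\in L+\mathbb N_0$ with $l\le\beta(s)$. It first hits $-l$ at a time $s'\ge e^{\sqrt l}\ge2k$. At such times the hitting density is at most $C(a+l)(s')^{-3/2}$. Afterwards the path starts from $-l$ and is killed at $-l-1$.

By reflection, times $s'\le s/2$ contribute at most
$$C(a+l)e^{-\sqrt l/2}(y_++l+1)s^{-3/2}.$$
Times $s'>s/2$ contribute at most $C(a+l)s^{-3/2}$, because the Green function of the killed motion started at $-l$ is at most $2$. Sum over $l$, using $a+l\le l(a_++L)$. ∎

For $k\le n$ define
$$\psi_k^\pm(r)=\mathbf E_{k,r}\big[q(S(n));\ S\ge\pm\beta\text{ on }[k,n]\big].$$
Recalling that $a=\gamma k-r$, put $I_k=[k^{1/4},k^{3/4}]$ and $\phi_k(r)=a\,w_k(r)1\{a\in I_k\}$.

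**Lemma 9.** *For all large $t$:*

(a) *$\psi_k^-(r)\le C\lambda v_t(a_++\beta(2k))w_k(r)$ for $k\le n/2$, with $C$ independent of $u$;*

(b) *$\psi_k^-(r)\le k^Cv_te^{\gamma r-dk}$ for $k\le n$.*

*Moreover:*

(c) $\displaystyle\limsup_{t\to\infty}\ \sup_{a\in I_k}\Big|\frac{\psi_k^\pm(r)}{\lambda v_t\phi_k(r)}-1\Big|\le\eta_k.$

*Proof.* By (1) and $q(\gamma n)=0$,
$$\psi_k^\pm(r)=v_tw_k(r)\sqrt{\pi/2}\;n^{3/2}\,\mathbf W_{k,a}\big[\Pi f_t(S(n));\ S\ge\pm\beta\text{ on }[k,n]\big].$$
Since $\Pi\le1$, Lemmas 7 and 8 give (a) and the upper bound in (c). Part (b) follows from (a) if $k\le n/2$. If $k>n/2$ it follows from (9) and (2).

For the lower bound in (c), keep only endpoints $y\in[\beta(n)^2,J]$. By Lemma 7, they carry $\lambda-o(1)$ of $\int y_+f_t$. For such $y$, the transition density from $a$ of the motion killed at $0$ is $(1+o(1))\sqrt{2/\pi}\,ay\,n^{-3/2}$. The conditioned path is a three-dimensional Bessel bridge.

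It suffices to show that this bridge satisfies $\beta(s)\le S(s)\le\gamma s/2$ on $[k,n]$ with probability at least $1-\eta_k-o(1)$, because then $\Pi\ge e^{-C/k}$. By the reflection formula, its part on $[k,n/2]$ has bounded density with respect to the Bessel process from $a$. Its reversed part on $[n/2,n]$ has bounded density with respect to the Bessel process from $y$.

The process from $y$ hits $\beta(n)$ with probability $\beta(n)/y=o(1)$. It reaches $\gamma n/4$ within time $n$ with probability $o(1)$.

The process from $a$ ever goes below the curve $\beta$ with probability at most
$$\frac{\beta(2k)}a+\sum_{i\ge1}\beta(2^{i+1}k)\,E\frac1{S(2^ik)}\le\frac{\beta(2k)}{k^{1/4}}+C\sum_{i\ge1}\frac{\beta(2^{i+1}k)}{\sqrt{2^ik}}=\eta_k.$$
Since $a\le k^{3/4}$, Gaussian bounds show that it ever exceeds $\gamma s/2$ with probability at most $\eta_k$. ∎

We record two consequences. First, Lemma 5 at scale $h$ and Lemma 9(a) give, for large $t$,
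$$P(\Omega_h\cap H_x)\le C_h\lambda v_t,\tag{10}$$
with $C_h$ independent of $u$. By (8), for every closed $F\subset K$ with Lebesgue measure $|F|$,
$$\limsup_{t\to\infty}P\Big(\sup_FV_t>m_t+u+1\Big)\le P(\Omega_h^c)+C_he^{-\gamma u}|F|.\tag{11}$$

Second, for fixed $h$, as $\ell\to\infty$,
$$\sup_r\mathbf E_{h^+,r}\Big[(|S(\ell)|+\beta(2\ell))\,w_\ell(R(\ell));\ S\ge-\beta\text{ on }[h^+,\ell],\ S(\ell)\notin I_\ell\Big]\to0.\tag{12}$$
To see this, note that only a bounded set of $r$ matters, and apply (1). By Lemma 8, the range $S(\ell)<\ell^{1/4}$ contributes at most $C_h\ell^{-3/4}$. The range $S(\ell)>\ell^{3/4}$ is a Gaussian tail.

## 5. The limit law on $K$

**Proposition 10.** *$Z_s(K)$ converges in probability to a finite $Z(K)\ge0$ with $P(Z(K)>0)>0$. Moreover $1\{\sup_KV_t\le m_t+u\}\to e^{-\lambda Z(K)}$ weakly in $L^2(P)$.*

Fix a large $k$ and put $\ell=k^+$. Limits are taken first in $t$ and then in $k$.

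A *box* $Q$ is an open planar square that meets $K$, has side $ke^{-k}$, and has its centre in $ke^{-k}\mathbb Z^2$. Let $Q'$ and $Q''$ be the concentric closed squares of sides $(k-2)e^{-k}$ and $(k-6)e^{-k}$. Put $K'=K\cap\bigcup Q''$. Then $|K\setminus K'|\le C/k$.

Delete from the path its successive excursions from a square $Q'$ to $\partial Q$. Let $\mathcal G_k$ be generated by the remaining pieces, each shifted to start at time $0$. Given $\mathcal G_k$, the deleted excursions are independent, by the strong Markov property. For $x\in K\cap Q''$, the disc $D_{x,k}$ lies in the interior of $Q'$, so $\mathcal G_k\subset\mathcal O_{x,k}$.

Call block $x$ *good* if $x\in K'$ and the event
$$G_x=H_x\cap\{S_x(\ell)\in I_\ell\}\cap\{S_x\ge\beta\text{ on }[\ell,n]\}$$
occurs. Let $X_Q$ count the good blocks with centre in $Q$. The $X_Q$ are independent given $\mathcal G_k$.

### Step 1. Successful blocks are good

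We show that
$$\lim_k\limsup_tP(\text{some successful block is not good})=0.\tag{13}$$
Fix $h$ and work on $\Omega_h$. By (10), blocks with centre outside $K'$ contribute at most $C_h/k$.

For $x\in K'$, apply Lemma 5 at scale $h$ and the Markov property at time $\ell$. They bound $P(\Omega_h\cap H_x\setminus G_x)$ by $o(v_t)$ plus
$$C\sup_r\mathbf E_{h^+,r}\Big[\psi_\ell^-(R(\ell))-1\{S(\ell)\in I_\ell\}\psi_\ell^+(R(\ell));\ S\ge-\beta\text{ on }[h^+,\ell]\Big].$$
For fixed $h$, the part with $S(\ell)\notin I_\ell$ is at most $\eta_kv_t$, by Lemma 9(a) and (12).

When $S(\ell)\in I_\ell$, Lemma 9(c) gives $\psi_\ell^--\psi_\ell^+\le\eta_k\psi_\ell^-$. So this part is at most $\eta_k\|\psi_{h^+}^-\|_\infty\le C_h\eta_kv_t$.

Sum over the $O(1/v_t)$ blocks. Letting $h\to\infty$ last proves (13).

### Step 2. Pairs

We show that
$$\lim_k\limsup_t\sum_QE[X_Q(X_Q-1)]=0.\tag{14}$$
For distinct blocks $x,y$ in the same box, let $j\in k+\mathbb N_0$ be minimal with $|x-y|>2e^{-j}$.

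*Case $j^+\le n$.* There are at most $Cj^de^{-dj}v_t^{-2}$ such pairs in total. Let
$$E_x=H_x\cap\{S_x\ge\beta\text{ on }[j^+,n]\}\supset G_x,$$
and write $\psi=\psi_{j^+}^+$. This function vanishes for $r>\gamma j^+-\beta(j^+)$. So Lemmas 9(b) and 3(a) give
$$\|\psi\|_\infty\le j^Cv_te^{dj-\gamma\beta(j)},\qquad E\psi(R_x(j^+))\le j^Cv_t.$$

The discs $D_{x,j}$ and $D_{y,j}$ are disjoint. Hence $E_x\in\mathcal O_{y,j}$, and $\Theta_{y,j}$ is $\mathcal O_{x,j}$-measurable. Apply Lemma 5 at $y$, then at $x$, and use (4):
$$P(E_x\cap E_y)\le\big(\|\psi\|_\infty+e^{-n^3}\big)E\Big[\Theta_{x,j}\Theta_{y,j}\big(\psi(R_x(j^+))+e^{-n^3}\big)\Big]\le j^Cv_t^2e^{dj-\gamma\beta(j)}.$$
These pairs contribute at most $\sum_{j\in k+\mathbb N_0}j^Ce^{-\gamma\beta(j)}=\eta_k$.

*Case $j^+>n$.* Here $|x-y|\le6n^{10}e^{-n}$. Put $s=n-30\log n$. Both blocks, with their $e^{-t}$-neighbourhoods, lie in $D_{x,s^+}$.

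If both blocks are successful, there are mesh points $z,z'$, one in each, such that $A(\nu)>m^2$ for $\nu=\frac12(\nu_{z,t}+\nu_{z',t})$. After rescaling $D_{x,s}$ to the unit disc, the two supports are at distance at least $t^{-C}$. At any point, one of the two Green potentials is therefore $O(\log t)$, and the other is at most $J+O(\log t)$.

So Lemma 4(a) applies with $\bar g=J/2+C\log t$. Take $\theta=2\gamma$, and note that $m-R(s)=\gamma J+S(s)+O(\log t)$. At height $R(s)$, the Poisson probability of $A(\nu)>m^2$ is at most $t^Ce^{-2dJ-2\gamma S(s)}$.

On $G_x$ we have $S_x(s)\ge\beta(s)$ and $S_x(\ell)\ge0$. Lemma 5 and (2) now give
$$P\big(G_x\cap\{A(\nu)>m^2\}\big)\le C_kt^Ce^{-2dJ-dn-\gamma\beta(s)}.$$
There are at most $t^Ce^{dn+2dJ}$ choices of $(x,y,z,z')$. Their total contribution tends to $0$ as $t\to\infty$. This proves (14).

### Step 3. Poisson approximation

Define
$$Y_Q=\int_{K\cap Q''}\phi_\ell(R_x(\ell))\,dx,\qquad y_Q=E[Y_Q\mid\mathcal G_k],\qquad Y^{(k)}=\sum_QY_Q.$$
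These variables depend on neither $t$ nor $u$. Deterministically $0\le Y_Q\le k^Ce^{-\gamma k^{1/4}}$, and $EY^{(k)}\le k^C$ by Lemma 3(a). Conditional independence gives
$$E\Big(Y^{(k)}-\sum_Qy_Q\Big)^2\le\sum_QEY_Q^2\to0.\tag{15}$$

By Lemma 5, Lemma 9(c) and (4), for $x\in K'$ and large $t$,
$$P(G_x\mid\mathcal G_k)=(1+O(\eta_k))\,\lambda v_t\,E[\phi_\ell(R_x(\ell))\mid\mathcal G_k]+e_x,\qquad E|e_x|\le Ce^{-ck^2}v_t.$$
The map $x\mapsto\phi_\ell(R_x(\ell))$ is continuous in $L^1$. This holds because $\phi_\ell$ is bounded, $R_x(\ell)$ is continuous in $x$, and its law has no atom in $(0,\infty)$. So the Riemann sums over blocks converge in $L^1$ to $Y_Q$ as $t\to\infty$.

Let $p_Q=P(X_Q\ge1\mid\mathcal G_k)$. We have $0\le X_Q-1\{X_Q\ge1\}\le X_Q(X_Q-1)$. Hence (14) yields
$$p_Q=(1+O(\eta_k))\lambda y_Q+e_Q,\qquad\lim_k\limsup_t\sum_QE|e_Q|=0.\tag{16}$$

The conditional probability that no block is good is $\prod_Q(1-p_Q)$. Dropping the errors $e_Q$ changes this product by at most $\sum|e_Q|$. Since $\max_Qy_Q\le\eta_k$, what remains is $\exp(-(1+O(\eta_k))\lambda\sum y_Q)$. This differs from $\exp(-\lambda\sum y_Q)$ by $O(\eta_k)$.

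Let $\chi_t$ be the indicator that no block is successful. With (13) and (15), we obtain
$$\lim_k\limsup_t\big\|E[\chi_t\mid\mathcal G_k]-e^{-\lambda Y^{(k)}}\big\|_2=0.\tag{17}$$

### Step 4. Removing the conditioning

For every square-integrable function $\chi$ of the stopped path, $E[\chi\mid\mathcal G_k]\to\chi$ in $L^2$. Indeed, replacing the deleted excursions by line segments gives a $\mathcal G_k$-measurable curve. It is within $2ke^{-k}$ of $B$ in the uniform metric modulo reparametrization. This proves the claim for bounded Lipschitz functions of the unparametrized curve. These functions are dense in $L^2$, because the curve determines its Brownian time parametrization, by counting successive small displacements.

Let $\chi$ be a weak subsequential limit of $\chi_t$. By (17), $\|E[\chi\mid\mathcal G_k]-e^{-\lambda Y^{(k)}}\|_2\to0$. Hence $e^{-\lambda Y^{(k)}}\to\chi$ in $L^2$.

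It follows that the weak limit is unique. It also follows that $Y^{(k)}$ converges in probability to some $Z(K)\in[0,\infty]$, and that $\chi=e^{-\lambda Z(K)}$.

By (8), with probability tending to $1$, the indicator $1\{\sup_KV_t\le m_t+u\}$ lies between the versions of $\chi_t$ for $u'$ and for $u$, for any fixed $u'<u$. Letting $u'\uparrow u$ gives the weak convergence in Proposition 10. Letting $u\to\infty$ and then $h\to\infty$ in (11) shows that $Z(K)<\infty$ a.s.

### Step 5. Identification of $Z(K)$

Where $R_x(\ell)>0$, the integrand of $Z_\ell(K)$ equals $\sqrt{\gamma\ell/R_x(\ell)}\,S_x(\ell)\,w_\ell(R_x(\ell))$. Split $K$ into four parts.

1. Points with $R_x(\ell)<\gamma\ell/4$ contribute at most $C\ell^{3/2}e^{-d\ell/2}$.
2. Other points with $S_x(\ell)\notin I_\ell$ give a contribution whose expected absolute value on $\Omega_h$ tends to $0$. This follows from Lemma 5 with $H=1$, and (12).
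3. Points of $K\setminus K'$ with $S_x(\ell)\in I_\ell$ give an expected contribution on $\Omega_h$ of at most $C_h\ell^{3/4}/k$. This follows from Lemma 5 and (1).
4. The remaining points contribute $(1+O(\ell^{-1/4}))Y^{(k)}$.

Thus $Z_\ell(K)\to Z(K)$ in probability. Here $\ell=k^+$ ranges over all large real numbers.

### Step 6. Nontriviality

Fix a large $h$. For $|a|\le1$, under $\mathbf W_{h^+,a}$, the event $\{S(s)\le\gamma s/2\text{ for all }s\ge h^+\}$ has probability at least $0.9$. On it, $\Pi\ge c$. Also the probability that $S(\ell)\in I_\ell$ tends to $1/2$. By (1),
$$\mathbf E_{h^+,r}\,\phi_\ell(R(\ell))\ge c_h\ell^{1/4}\qquad\text{when }|\gamma h^+-r|\le1.$$
For each $x\in K$, we have $P(|S_x(h^+)|\le1)>0$, by the remark after Lemma 5. The lower bound in Lemma 5 therefore gives $EY^{(k)}\ge c\ell^{1/4}$.

By (16), $\liminf_t\sum_QP(X_Q\ge1)>0$ for some fixed large $k$. There are finitely many boxes, so $\liminf_tP(\chi_t=0)>0$. This says that $Ee^{-\lambda Z(K)}<1$, and completes the proof of Proposition 10. ∎

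## 6. Proof of Theorem 2

We use the following consequence of scaling and the strong Markov property. Suppose that at a stopping time before $\tau$ the path is at $\xi\in\mathbb R^d$, and that $|\xi|+\rho\le1$. Then $\xi+\rho U\subset U$. The part of the path from that time until it leaves $\xi+\rho U$ generates a field bounded above by $V_t$. Given the past, this field has the law of $V_{t+\log\rho}((\cdot-\xi)/\rho)$. Note also that $m_{t+\log\rho}=m_t+\gamma\log\rho+o(1)$.

**Upper tightness.** With some probability $p_0>0$, the path hits $\{x\in\mathbb R^d:0.45\le|x|\le0.55\}$ before $\tau$. Taking $\rho=1/10$ gives, for $b>0$ and large $t$,
$$p_0\,P(V^*_{t-\log10}>b)\le P\Big(\sup_{K_{1/4}}V_t>b\Big).$$
By (11),
$$\lim_{u\to\infty}\limsup_tP(V_t^*>m_t+u)=0.\tag{18}$$

**Points outside $K_\delta$.** We claim that, for each $u$,
$$\lim_{\delta\to0}\limsup_tP\Big(\sup_{x\notin K_\delta}V_t(x)>m_t+u\Big)=0.\tag{19}$$

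First consider $|x|<\delta$. By scaling and (18), the field generated before leaving $\rho U$ exceeds $m_t+u$ with probability tending to $0$, as $t\to\infty$ and then $\rho\to0$. For fixed $\rho$, the rest of the path has compact range and a.s. avoids $0$. So it avoids the disc of radius $2\delta$ about $0$ with probability tending to $1$ as $\delta\to0$.

Next consider $|x|>1-\delta$. The field vanishes for $|x|>1+e^{-t}$. Running the path until it leaves $2U$ only increases the field. After scaling by $1/2$, apply (11) with $K=K_{1/4}$ and $F=\{x:\big||x|-\tfrac12\big|\le\delta\}$. Let $\delta\to0$ and then $h\to\infty$. This proves (19).

**Convergence.** The indicators in Proposition 10 decrease as $\delta\downarrow0$. So $Z(K_\delta)$ increases to a limit $Z$. By (19),
$$1\{V_t^*\le m_t+u\}\to\exp(-\kappa Ze^{-\gamma u})\quad\text{weakly in }L^2(P).$$
This is the asserted convergence. By (18), $Z<\infty$ a.s.

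**Positivity.** Let $p=P(Z=0)$. Proposition 10 gives $p<1$.

For $\rho<1/2$, run the path until it leaves $\rho U$, at a point $\xi\in\mathbb R^d$. Then run it until it leaves $\xi+\rho U$. Up to translation, the two parts are independent copies of each other. If $|\xi|\le1/2$, both are completed by time $\tau$. Therefore
$$P(V_t^*\le m_t+u)\le P(V^*_{t+\log\rho}\le m_t+u)^2+P(\rho|B_\tau|>1/2).$$
Let $t\to\infty$, then $u\to-\infty$, then $\rho\to0$. This gives $p\le p^2$, so $p=0$. ∎
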